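\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\Zp{\mathbb{Z}_{p}}
\def\Qp{\mathbb{Q}_{p}}
\def\cC{\mathcal{C}}
\def\oC{\overline{\mathcal{C}}}

\begin{document}

\title[Fourier frames for self-similar measures]{Fourier frames for self-similar measures in $\mathbb{Q}_p$ and $\mathbb{R}^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we decide whether a self-similar Cantor measure in $\Qp$ or $\R^d$ admits a Fourier frame, for every digit set and all but countably many contraction ratios. A frame exists if and only if the digit set is determined by the zeros of its Fourier transform. Consequently almost every such measure has a Fourier frame. So does the classical Cantor measure of ratio $\rho<1/2$ whenever $1/\rho$ is not an algebraic integer. We also characterize the existence of frames in integer bases. In a prime power base it is equivalent to spectrality and to tiling, whereas in base $30$ there is a Cantor measure with a Fourier frame and no orthogonal Fourier basis.
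\end{abstract}

\maketitle

\section{Introduction}

Our problem makes sense on any locally compact Abelian group $G$, and we shall treat it for $G=\Qp$ and $G=\R^d$. Let $\mu$ be a Borel probability measure on $G$, and write $e_\xi$ for the character attached to $\xi\in\widehat G$. We say that $\mu$ admits a {\em Fourier frame} if there are a countable set $\Lambda\subset\widehat G$ and constants $0<A\le B<\infty$ such that
$$
A\|f\|^2\le\sum_{\lambda\in\Lambda}|\langle f,e_\lambda\rangle|^2\le B\|f\|^2\qquad(f\in L^2(\mu)).
$$
The frame is {\em tight} if $A=B$. The measure is {\em spectral} if $\{e_\lambda\}_{\lambda\in\Lambda}$ can be chosen to be an orthonormal basis. The problem is to recognize the measures which have such stable Fourier expansions.

For the Haar measure restricted to a set, Fuglede \cite{Fug} conjectured that spectrality is equivalent to tiling. This is false in Euclidean spaces \cite{Tao}, already in the plane \cite{Zhang}. It is true in $\Qp$, by the work of Fan, Fan and Shi \cite{FFS} on compact open sets and of Fan, Fan, Liao and Shi \cite{FFLS} on Borel sets. Frames, on the other hand, exist for all subsets of $\R$ of positive finite measure \cite{NOU}.

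Much less is known about frames for singular measures. Jorgensen and Pedersen \cite{JP} found that the Cantor measure of ratio $1/4$ is spectral and that of ratio $1/3$ is not. Dai \cite{Dai} proved that the Cantor measure of ratio $\rho$ is spectral only when $1/\rho$ is an even integer. Self-similar spectral measures were constructed in $\R$ by {\L}aba and Wang \cite{LW}, and in $\Qp$ in \cite{FFS}. Strichartz \cite{Str00} asked whether the middle third Cantor measure has at least a Fourier frame, and the same question arises for every non-spectral self-similar measure (see \cite{DLW}). Without overlaps, the weights must be equal \cite{DL}. Non-spectral singular measures with frames were obtained in \cite{HLL,LaiW}, but these constructions are not self-similar. Recently de Dios Pont, Liehr and Taylor \cite{DLT} answered Strichartz's question negatively, for all odd integer values of $1/\rho$.

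This might suggest that frames are as rare as orthonormal bases among self-similar Cantor measures. We shall prove that almost all of these measures have frames, and that the obstruction is arithmetic and is the same in $\Qp$ as in $\R^d$.

Let us fix the setting. Let $\rho$ be a scalar with $0<|\rho|<1$, and let $D\subset G$ be a set of $N\ge2$ digits with $0\in D$. The {\em self-similar measure} $\mu=\mu_{\rho,D}$ is the law of $\sum_{j\ge0}\rho^jx_j$, where the $x_j$ are independent and uniformly distributed in $D$. Let $K$ be its support. We always assume the following separation condition.
\begin{itemize}
\item If $G=\R^d$, the sets $a+\rho K$ ($a\in D$) are disjoint.
\item If $G=\Qp$, the digits lie in $\Zp$ and are distinct modulo $\rho\Zp$, and $N<|\rho|_p^{-1}$.
\end{itemize}
Put $D_n=D+\rho D+\cdots+\rho^{n-1}D$.

Let $E\subset G$ be finite, and let $\langle E\rangle$ be the group which it generates, {\em with the discrete topology}. For a function $f$ on $E$ and a character $\chi$ of $\langle E\rangle$, put
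$$
\|f\|^2=\frac1{\sharp E}\sum_{a\in E}|f(a)|^2,\qquad \widehat f(\chi)=\frac1{\sharp E}\sum_{a\in E}f(a)\overline{\chi(a)},
$$
and let $Z(E)=\{\chi:\widehat{1_E}(\chi)=0\}$. We say that $E$ is {\em determined} by a set $Z\subset Z(E)$ if the constants are the only functions on $E$ whose Fourier transforms vanish on $Z$. When this holds for $Z=Z(E)$, we say that $E$ is {\em determined by its zeros}. To quantify this property, let $\kappa(E)\in[1,\infty]$ be the infimum of $B/A$ over the positive measures $\tau$ on $Z(E)$ and the constants $A,B>0$ such that
\begin{equation}\label{kappa}
A\|f\|^2\le\int|\widehat f|^2\,d\tau\le B\|f\|^2\qquad\text{whenever }\sum_{a\in E}f(a)=0 .
\end{equation}
Thus $\kappa(E)<\infty$ exactly when $E$ is determined by its zeros.

The ratio $\rho$ is said to be {\em free} over $D$ if a finite sum $\sum\rho^jg_j$ with $g_j\in\langle D\rangle$ vanishes only when all the $g_j$ do. For a given $D$, all but countably many ratios are free. If the digits are rational, every transcendental ratio is free.

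\begin{theorem}\label{main}
Suppose that $\rho$ is free over $D$. Then the following are equivalent:\\
\indent{\rm (a)} $\mu_{\rho,D}$ admits a Fourier frame;\\
\indent{\rm (b)} $\sup_n\kappa(D_n)<\infty$;\\
\indent{\rm (c)} $D$ is determined by its zeros.\\
The implications {\rm (a)}$\Rightarrow${\rm (b)}$\Rightarrow${\rm (c)} hold for every $\rho$.
\end{theorem}

Suppose that $D=\{0,a_1,\dots,a_{N-1}\}$ with $a_1,\dots,a_{N-1}$ linearly independent over $\Q$. Then $D$ is determined by the characters $a_j\mapsto e^{2\pi i sj/N}$, $1\le s<N$. This gives the following consequence.

\begin{corollary}
For each $N$, the measure $\mu_{\rho,D}$ admits a Fourier frame for Haar-almost every pair $(\rho,D)$ satisfying the separation condition.
\end{corollary}

With two digits we can also treat most algebraic ratios.

\begin{theorem}\label{two}
Let $D=\{0,1\}$ and $0<|\rho|<1/2$.\\
\indent{\rm (a)} If $\rho\in\R$ and $1/\rho$ is not an algebraic integer, then $\mu_{\rho,D}$ admits a Fourier frame.\\
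\indent{\rm (b)} If $\rho\in\Qp$ is not an algebraic integer, then $\mu_{\rho,D}$ admits a Fourier frame.
\end{theorem}

For instance, the middle fifth Cantor measure ($\rho=2/5$) has a Fourier frame.

Integer bases are far from free, but the same criterion holds for them. Let $b\ge3$ be an integer and $D\subset\{0,\dots,b-1\}$. After a dilation we may assume that $\gcd D=1$. We identify the characters of $\Z$ with the points of the unit circle, and put
$$
m(z)=\frac1N\sum_{a\in D}z^a,\qquad W=\{\omega:\ m(\omega)=0,\ \omega^{b^h}=1\text{ for some }h\ge1\}.
$$

\begin{theorem}\label{integer}
Let $G=\R$, $\rho=1/b$, $D\subset\{0,\dots,b-1\}$ and $\gcd D=1$. Then $\mu_{\rho,D}$ admits a Fourier frame if and only if $\sup_n\kappa(D_n)<\infty$. For this it is necessary that $D$ be determined by $W$, and sufficient that $D$ be determined by $\{\omega\in W:\omega^b=1\}$.
\end{theorem}

Following \cite{FFS}, we call a finite set of integers {\em $p$-homogeneous} if, for each $i\ge0$, either all its non-empty classes modulo $p^i$ split into $p$ non-empty classes modulo $p^{i+1}$, or none of them splits. The next theorem shows that, for the ratio $p^\gamma$, the self-similar spectral measures of \cite{FFS} are the only ones with a frame.

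\begin{theorem}\label{primepower}
Let $D\subset\{0,\dots,p^\gamma-1\}$, and let either $G=\Qp$, $\rho=p^\gamma$, or $G=\R$, $\rho=p^{-\gamma}$. Then the following are equivalent:\\
\indent{\rm (a)} $\mu_{\rho,D}$ admits a Fourier frame;\\
\indent{\rm (b)} $\mu_{\rho,D}$ is spectral;\\
\indent{\rm (c)} $D$ is $p$-homogeneous;\\
\indent{\rm (d)} $D$ tiles $\Z/p^\gamma\Z$.
\end{theorem}

This rigidity does not extend to all integer bases.

\begin{theorem}\label{thirty}
Let $G=\R$, $\rho=1/30$ and $D=\{0,1,7,13,19,20\}$. Then $\mu_{\rho,D}$ admits a Fourier frame but no tight Fourier frame. In particular it is not spectral.
\end{theorem}

To our knowledge, these theorems give the first self-similar Cantor measures which have a Fourier frame without being spectral. We do not know whether $\sup_n\kappa(D_n)<\infty$ is sufficient for the countably many remaining ratios. Our frames are not explicit.

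The proofs of existence use several earlier ideas. We first construct a frame measure in the sense of Dutkay, Han and Weber \cite{DHW}. We then discretize it by the theorem of Freeman and Speegle \cite{FS}, which rests, like \cite{NOU}, on the solution of the Kadison--Singer problem \cite{MSS}. Averages over high frequencies recover the norm of $L^2(\mu)$, as in Strichartz's work \cite{Str90}. The new point is that, by weighting these averages, one recovers every operator built from a positive definite function on the {\em discrete} group $G$. Discontinuous characters thereby become available, and their zeros are enough.

The paper proceeds as follows. Section 2 contains the preliminaries and a criterion for the existence of frames. Theorem \ref{main} is proved in Section 3, Theorem \ref{two} in Section 4 and Theorem \ref{integer} in Section 5. Section 6 deals with $\Z/p^\gamma\Z$ and Theorem \ref{primepower}. Section 7 gives three examples, the last of which proves Theorem \ref{thirty}.

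\section{Preliminaries}

In this section we describe the translations which preserve a part of $\mu$. We then show how they produce limits of frame operators, and how such limits can be assembled into a frame.

\subsection{Coding of the measure}

The characters are $e_\xi(z)=e^{2\pi i\xi\cdot z}$ on $\R^d$ and $e_\xi(z)=e^{2\pi i\{\xi z\}}$ on $\Qp$, where $\{\cdot\}$ is the $p$-adic fractional part.

Let $\Sigma=D^{\N}$, let $\sigma$ be the shift, and write $x|n=(x_0,\dots,x_{n-1})$. The map $\pi x=\sum\rho^jx_j$ is a homeomorphism from $\Sigma$ onto $K$. It carries the uniform product measure to $\mu$, and we denote both measures by $\mu$. Applied to finite words, $\pi$ identifies $D^n$ with $D_n$.

If $G=\Qp$, put $U=\Zp$. If $G=\R^d$, let $U$ be the closed ball centered at $0$ whose radius is half the least distance between two of the sets $a+\rho K$. In both cases
\begin{equation}\label{sep}
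\pi x-\pi y\in\rho^nU\quad\Longrightarrow\quad x|n=y|n .
\end{equation}
A bounded set $U'$ is covered by finitely many sets whose differences lie in $U$. Hence
\begin{equation}\label{regular}
\mu(z+\rho^nU')\le C_{U'}N^{-n}\qquad(z\in G,\ n\ge0).
\end{equation}
Fix a continuous positive definite function $\eta\ge0$ supported in $U$, with $\eta(0)=1$, and put
$$
c_0=\iint\eta(\pi x-\pi y)\,d\mu(x)d\mu(y)>0 .
$$

Let $H=L^2(\mu)$. Let $V_n$ be the space of functions of $x|n$, and $P_n$ the orthogonal projection onto $V_n$. Thus $P_0$ projects onto the constants. For a bounded operator $S$ on $H$, let $S^{(n)}$ be the operator $I\otimes S$ on $H=V_n\otimes H$, which acts on the digits $x_n,x_{n+1},\dots$ only. Then
\begin{equation}\label{shift}
\langle S^{(n)}f,g\rangle=\langle S1,1\rangle\langle f,g\rangle\qquad(f,g\in V_n).
\end{equation}
In particular $S^{(n)}\to\langle S1,1\rangle I$ weakly. Weak and strong convergence of operators always refer to the weak and strong operator topologies.

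\subsection{Partial translations}

Write $x\sim y$ if $x_j=y_j$ for all large $j$. The following lemma is in the spirit of \cite{EKM}.

\begin{lemma}\label{overlap}
Let $t\in G$. For almost every $x$ such that $\pi x+t\in K$, the sequence $y$ defined by $\pi y=\pi x+t$ satisfies $y\sim x$.
\end{lemma}

\begin{proof}
Let $\Omega=\{x:\pi x+t\in K\}$. We may assume that $\mu(\Omega)>0$. On $\Omega$ put
$$
t_n=\pi\sigma^ny-\pi\sigma^nx=\rho^{-n}\big(t+\pi(x|n)-\pi(y|n)\big).
$$
We must show that, almost everywhere on $\Omega$, some $t_n$ is zero.

{\em Step I: for almost every $x\in\Omega$, we have $t_n\notin U\setminus\{0\}$ for all large $n$.}
The function $q(s)=\mu(K\cap(K-s))$ is upper semicontinuous. If $q(s)=1$ then $K+s\subset K$, which forces $s=0$. Indeed, in $\R^d$ the set $K$ is bounded, and in $\Qp$ it has Haar measure zero and so contains no coset of a non-zero subgroup $s\Zp$. Therefore $q\le q_0<1$ on $U\setminus\rho U$.

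If $t_n\in U$, then (\ref{sep}) shows that the conditional measure of $\Omega$ in the cylinder defined by $x|n$ equals $q(t_n)$. If $t_n\in\rho U$, then (\ref{sep}) gives $x_n=y_n$ and $t_{n+1}=t_n/\rho$. So $t_n\in U\setminus\{0\}$ implies $t_l\in U\setminus\rho U$ for some $l\ge n$, and at level $l$ the conditional measure is at most $q_0$. By the martingale convergence theorem, these conditional measures tend to $1$ almost everywhere on $\Omega$. This proves Step I.

{\em Step II: $\mu(t_n\in U\mid\Omega)\to1$.}
In $\Qp$ we always have $t_n\in U$. Let $G=\R^d$ and choose $h$ with $\rho^h(K-K)\subset U$. By (\ref{sep}), the word $y|n$ is determined on $\Omega$ by $x|(n+h)$. So we can write, on $\Omega$,
$$
\pi\sigma^ny=s_n+\rho^h\pi\sigma^{n+h}x ,
$$
where $s_n$ is a uniformly bounded function of $x|(n+h)$.

By (\ref{regular}), the law of $y$ under $\mu(\cdot\mid\Omega)$ has a bounded density with respect to $\mu$. Hence the law of $\pi\sigma^ny$ tends to $\mu$. Since $P_{n+h}1_\Omega\to1_\Omega$ in $L^1$, and $\sigma^{n+h}x$ is independent of $x|(n+h)$, we get
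$$
\widehat\mu(\xi)=\widehat\mu(\rho^h\xi)\,\frac1{\mu(\Omega)}\int_\Omega\overline{e_\xi(s_n)}\,d\mu+o(1)\qquad(\xi\in\R^d).
$$
The real analytic function $\widehat\mu$ is non-zero on a dense set. It follows that the law of $s_n$ under $\mu(\cdot\mid\Omega)$ tends to the uniform measure on $D_h$. So, with conditional probability tending to $1$, there is $u\in D^h$ with $s_n-\pi u\in\rho^hU$. In that case (\ref{sep}) shows that $\sigma^ny$ begins with $u$, and $t_{n+h}=\rho^{-h}(s_n-\pi u)\in U$.

The two steps give $\mu(t_n=0\mid\Omega)\to1$.
\end{proof}

For $t\in G$, define
$$
T_tf(x)=\begin{cases}f(y)&\text{if there is }y\sim x\text{ with }\pi x-\pi y=t,\\ 0&\text{otherwise.}\end{cases}
$$
Changing finitely many digits preserves $\mu$, so $\|T_t\|\le1$. We call a function $\varphi$ on $G$ {\em admissible} if it is positive definite on the discrete group $G$ and $\varphi(t)T_t\ne0$ for only finitely many $t$. We then put
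$$
S_\varphi=\sum_t\varphi(t)T_t .
$$
Recall that a positive definite function on a subgroup stays positive definite when it is extended by zero.

\subsection{Limits of frame operators}

To a finite positive measure $\nu$ on $\widehat G$ we attach the positive compact operator $X_\nu$ given by
$$
\langle X_\nu f,f\rangle=\int|\langle f,e_\xi\rangle|^2\,d\nu(\xi).
$$
These operators form a convex cone $\cC$. By Bochner's theorem, they are the integral operators with kernel $F(\pi x-\pi y)$, where $F$ is continuous and positive definite. Let $\oC$ be the cone of weak limits of sequences in $\cC$.

The next lemma turns weak convergence into approximation in norm. The use of convex combinations of compact operators for this purpose is classical (compare \cite{ABJS,Arv}).

\begin{lemma}\label{mazur}
Let $S\in\oC$, and let $u_n$ be positive contractions of finite rank which tend strongly to $I$. For all $\varepsilon>0$ and $n_0$, some $X\in\cC$ lies within $\varepsilon$ in norm of a convex combination of the operators $u_nSu_n$, $n\ge n_0$. Moreover, $\oC$ is closed under weak limits of sequences.
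\end{lemma}

\begin{proof}
Let $X_n\in\cC$ tend weakly to $S$. The operators $X_n-u_nSu_n$ are compact and uniformly bounded, and they tend to $0$ in the weak operator topology. The dual of the Banach space of compact operators is the trace class, so they also tend to $0$ in the weak topology of this Banach space. The first assertion now follows from Mazur's theorem.

In particular, $S$ is the strong limit of a sequence in $\cC$ with norms at most $\|S\|+1$. The second assertion follows, because the weak operator topology is metrizable on bounded sets.
\end{proof}

\begin{proposition}\label{realize}
If $\varphi$ is admissible, then $S_\varphi\in\oC$. In particular $I\in\oC$.
\end{proposition}

\begin{proof}
Let $X_n^t$ be the integral operator with kernel
$$
N^n\eta\big(\rho^{-n}(\pi x-\pi y-t)\big).
$$
By (\ref{regular}) and Schur's test, these operators are uniformly bounded on $L^\infty(\mu)$ and on $H$. By (\ref{sep}) we have $X_n^0=(X_0^0)^{(n)}$, so $X_n^0\to c_0I$ weakly.

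Let $f$ be bounded. If there is $y\sim x$ with $\pi x-t=\pi y$, then $X_n^tf(x)=T_tX_n^0f(x)$. For almost every other $x$, Lemma \ref{overlap} gives $\pi x-t\notin K$, so that $X_n^tf(x)=0$ for large $n$. By dominated convergence, $X_n^tf-T_tX_n^0f\to0$ in $H$. Hence $X_n^t\to c_0T_t$ weakly.

Suppose that $\varphi$ has finite support. The function $z\mapsto\sum_t\varphi(t)\eta(\rho^{-n}(z-t))$ is continuous and positive definite. So $\sum_t\varphi(t)X_n^t$ belongs to $\cC$, and it tends weakly to $c_0S_\varphi$.

In general, multiply $\varphi$ by finitely supported positive definite functions which tend to $1$ at the finitely many points where $\varphi(t)T_t\neq0$. Normalized autocorrelations of F{\o}lner sets will do. Then pass to the limit by Lemma \ref{mazur}.
\end{proof}

\subsection{A criterion for Fourier frames}

We shall use the discretization theorem of Freeman and Speegle \cite{FS} in the following form. {\em Let $(\psi_\xi)$ be a bounded measurable family in a separable Hilbert space, indexed by a $\sigma$-finite measure space with measure $\nu$ and measurable points. If $\int|\langle f,\psi_\xi\rangle|^2d\nu(\xi)$ is bounded above and below by positive multiples of $\|f\|^2$, then some sequence $(\psi_{\xi_j})$ is a frame.} When the $\psi_\xi$ are unit vectors, the number of repetitions of each of them is at most the upper frame bound. So the repetitions can be removed.

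We say that $S\ge AI$ {\em essentially} if $S+L\ge AI$ for some compact self-adjoint operator $L$.

\begin{proposition}\label{criterion}
Suppose that there are constants $0<A\le B$ with the following property. For all $k\ge0$ and $\varepsilon>0$, there is $S\in\oC$ such that
$$
\|S\|\le B,\qquad\|P_kSP_k\|\le\varepsilon,\qquad S\ge AI\ \text{ essentially}.
$$
Then $\mu$ admits a Fourier frame.
\end{proposition}

\begin{proof}
Since $\|SP_k\|^2\le B\|P_kSP_k\|$, we can also make $\|SP_k\|$ as small as we wish. Put $\varepsilon_r=2^{-r-2}A$, $k_0=-1$, $P_{-1}=0$ and $S_0=AI$. We construct integers $k_0<k_1<\cdots$ and operators $S_r\in\oC$, $X_r\in\cC$ such that $\|S_r\|\le B$, $\|S_rP_{k_r}\|\le\varepsilon_r$, and
\begin{equation}\label{lower}
X_0+\cdots+X_{r-1}+S_r\ge A_rI,\qquad A_r:=A-\sum_{i<r}\varepsilon_i,
\end{equation}
\begin{equation}\label{local}
\|X_r\|\le B+\varepsilon_r,\qquad\|X_rP_{k_r}\|\le2\varepsilon_r,\qquad\|X_r(I-P_{k_{r+2}})\|\le\varepsilon_r .
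\end{equation}

Suppose that $k_r$, $S_r$ and $Y=X_0+\cdots+X_{r-1}$ have been found. Choose $k_{r+1}>k_r$ so that, if $r\ge1$, the compact operator $X_{r-1}$ satisfies the last inequality in (\ref{local}). By hypothesis there is $S_{r+1}\in\oC$ with $\|S_{r+1}\|\le B$, $\|S_{r+1}P_{k_{r+1}}\|\le\varepsilon_{r+1}$, and $S_{r+1}\ge AI$ essentially.

Take a quasicentral approximate unit for $S_{r+1}$ \cite{Arv}. This is a sequence of positive contractions $u_n$ of finite rank which tend strongly to $I$ and satisfy $\|u_nS_{r+1}-S_{r+1}u_n\|\to0$. Put $v_n=(I-u_n^2)^{1/2}$. Then $v_n\to0$ strongly, and $v_n$ asymptotically commutes with $S_{r+1}$, by polynomial approximation. Hence, with errors tending to zero in norm,
$$
S_{r+1}=u_nS_{r+1}u_n+v_nS_{r+1}v_n+o(1)\ge Av_n^2+o(1).
$$
As $Y$ is compact, we have $Y=u_nYu_n+o(1)$. Therefore
$$
Y+u_nS_ru_n+S_{r+1}\ge A_ru_n^2+Av_n^2+o(1)\ge A_rI+o(1).
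$$
Also $\|u_nS_ru_n\|\le B$ and $\|u_nS_ru_nP_{k_r}\|\le\varepsilon_r+o(1)$. These three estimates pass to convex combinations. So Lemma \ref{mazur} gives $X_r\in\cC$ which satisfies the first two inequalities in (\ref{local}), and (\ref{lower}) with $r+1$ in place of $r$. This completes the construction.

By (\ref{local}), $X_r$ is within $6\varepsilon_r$ of its compression to the range of $P_{k_{r+2}}-P_{k_r}$. These ranges are orthogonal for indices $r$ of the same parity. Hence the partial sums of $\sum X_r$ are bounded. Since $S_r\to0$ strongly, (\ref{lower}) gives $\sum X_r\ge\frac12AI$.

Write $X_r=X_{\nu_r}$ and $\nu=\sum\nu_r$. We have shown that $\int|\langle f,e_\xi\rangle|^2d\nu$ is comparable to $\|f\|^2$. Taking characters for $f$, we see that $\nu$ is locally finite, hence $\sigma$-finite. The discretization theorem provides a Fourier frame.
\end{proof}

\section{Self-similar measures with free ratio}

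This section contains the proof of Theorem \ref{main}. The implication (b)$\Rightarrow$(c) is clear, since $D_1=D$.

\subsection{Frame property implies determination by zeros}

Here $\rho$ is arbitrary. The following proposition proves (a)$\Rightarrow$(b). It generalizes the non-existence theorem of \cite{DLT} (see Example 1 in Section 7).

\begin{proposition}\label{necessary}
Suppose that $\mu$ has a Fourier frame with bounds $A$ and $B$. Then for every $n$ there is a positive measure $\tau$ on $Z(D_n)$ which satisfies {\rm (\ref{kappa})} with the same bounds.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the set of frequencies. We regard a function $f$ on $D_n$ as an element of $V_n$. Let $\chi_{k,\lambda}$ be the restriction of $e_{\rho^k\lambda}$ to $\langle D_n\rangle$. By the independence of the digits,
$$
\langle f\circ\sigma^k,e_\lambda\rangle=c_k(\lambda)\,\widehat f(\chi_{k,\lambda}),
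$$
where $c_k(\lambda)$ does not depend on $f$. So the measure $\tau_k=\sum_{\lambda\in\Lambda}|c_k(\lambda)|^2\delta_{\chi_{k,\lambda}}$ satisfies
\begin{equation}\label{window}
A\|f\|^2\le\int|\widehat f|^2d\tau_k\le B\|f\|^2\qquad\text{for all }f.
\end{equation}
Taking for $f$ the indicator function of a point, we see that the mass of $\tau_k$ is at most $BN^n$. The dual of $\langle D_n\rangle$ is compact and metrizable. So a subsequence of $(\tau_k)$ has a weak-$*$ limit $\tau_\infty$, which again satisfies (\ref{window}).

Now
$$
|\widehat{1_{D_n}}|^2\,\tau_k=\sum_{\lambda\in\Lambda}|\widehat\mu(\lambda)|^2\,\delta_{\chi_{k,\lambda}} .
$$
The coefficients on the right are summable and do not depend on $k$. For each $\lambda$, the characters $\chi_{k,\lambda}$ tend to the trivial character as $k\to\infty$. Hence $|\widehat{1_{D_n}}|^2\tau_\infty$ is concentrated at the trivial character. This character contributes nothing to (\ref{window}) when $f$ has mean zero. So we can take for $\tau$ the restriction of $\tau_\infty$ to $Z(D_n)$.
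\end{proof}

\subsection{Determination by zeros implies frame property}

Assume that $\rho$ is free and that $D$ is determined by its zeros. Then $D$ is determined by finitely many characters $\chi_1,\dots,\chi_r\in Z(D)$. On the functions on $D$, let $J$ be the projection onto the constants, and let $Mf=\sum_s\widehat f(\chi_s)\chi_s$. There are constants $0<A\le B$ with
$$
A(I-J)\le M\le B(I-J).
$$
Denote by $J_i$ and $M_i$ the same operators acting on the digit $x_i$.

Fix $k$. For $j\ge k$, define a function $\varphi_j$ on the direct sum $\Gamma_j=\bigoplus_{i=k}^j\rho^i\langle D\rangle$ by
$$
\varphi_j\Big(\sum_{i=k}^j\rho^ig_i\Big)=N^{-(j-k+1)}\sum_{s=1}^r\chi_s(g_j),
$$
and extend it by zero. It is positive definite, being a positive combination of characters of $\Gamma_j$. If $x\sim y$ and $\pi x-\pi y\in\Gamma_j$, then $x_i=y_i$ for all $i\notin[k,j]$, because $\rho$ is free. Hence $\varphi_j$ is admissible and
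$$
S_{\varphi_j}=J_k\cdots J_{j-1}M_j .
$$
The series $\sum_{j\ge k}J_k\cdots J_{j-1}(I-J_j)$ telescopes, and it converges strongly to $I-P_k$. Therefore $S=\sum_{j\ge k}S_{\varphi_j}$ converges strongly, and
$$
A(I-P_k)\le S\le B(I-P_k).
$$
By Proposition \ref{realize} and Lemma \ref{mazur}, $S\in\oC$. Proposition \ref{criterion} now gives a Fourier frame, and Theorem \ref{main} is proved.

\section{Cantor measures with two digits}

We now prove Theorem \ref{two}. If $\rho$ is algebraic, the projections $J_i$ may no longer be available. We replace them by operators which use only the translations $0$ and $\pm\rho^i$.

Let $D=\{0,1\}$. Let $F_i$ be the operator which flips the digit $x_i$, and let $Q_i=(I-F_i)/2$. Fix integers $k<l$. For $k\le j<l$, put
$$
\mathcal I_j=\{i:j<i<l\}\ \text{ if }G=\R,\qquad\mathcal I_j=\{i:k\le i<j\}\ \text{ if }G=\Qp .
$$

\begin{lemma}\label{relation}
Let $\rho$ be as in Theorem \ref{two}. Suppose that $x\sim y$ and
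$$
\pi x-\pi y=n\rho^j+\sum_{i\in\mathcal I_j}\epsilon_i\rho^i\qquad(n\in\Z,\ \epsilon_i\in\{0,\pm1\}).
$$
Then $x_j-y_j=n$, $x_i-y_i=\epsilon_i$ for $i\in\mathcal I_j$, and $x_i=y_i$ for all other $i$.
\end{lemma}

\begin{proof}
Otherwise there is a non-trivial finite relation $\sum c_i\rho^i=0$ with integer coefficients, where $|c_i|\le2$ for $i\in\mathcal I_j$ and $|c_i|\le1$ for $i\notin\mathcal I_j\cup\{j\}$. Let $i_0<i_1$ be the least and the greatest index of a non-zero coefficient.

Let $G=\R$. If $i_0<j$, then $c_{i_0}=\pm1$. If $i_0\ge j$, then $|c_{i_0}|\le2|\rho|/(1-|\rho|)<2$, and again $c_{i_0}=\pm1$. So $1/\rho$ is an algebraic integer, a contradiction.

Let $G=\Qp$. If $i_1>j$, then $c_{i_1}=\pm1$ and $\rho$ is an algebraic integer, which is excluded. If $i_1\le j$, then $c_{i_0}\in\{\pm1,\pm2\}$. This contradicts $|c_{i_0}|_p\le|\rho|_p<1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
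Let $\varphi_j$ be the convolution of $\frac12\sum_{n\in\Z}(-1)^n\delta_{n\rho^j}$ with all the functions
$$
\tfrac13\delta_{-\rho^i}+\tfrac23\delta_0+\tfrac13\delta_{\rho^i}\qquad(i\in\mathcal I_j).
$$
Each factor is positive definite, hence so is $\varphi_j$. By Lemma \ref{relation}, $\varphi_j$ is admissible and
$$
S_{\varphi_j}=Q_j\prod_{i\in\mathcal I_j}\big(I-\tfrac23Q_i\big).
$$
The Walsh functions $\prod_{i\in E}(-1)^{x_i}$, with $E\subset\N$ finite, form an orthonormal basis of $H$. Each of them is an eigenvector of $\sum_{k\le j<l}S_{\varphi_j}$. If $E\cap[k,l)$ has $r$ elements, the eigenvalue is $\sum_{0\le s<r}3^{-s}$. Letting $l\to\infty$, we obtain a strong limit $S\in\oC$ with
$$
I-P_k\le S\le\tfrac32(I-P_k).
$$
We conclude by Proposition \ref{criterion}.
\end{proof}

\section{Self-similar measures in integer bases}

In this section $G=\R$, $\rho=1/b$, $D\subset\{0,\dots,b-1\}$ and $\gcd D=1$. We prove a more detailed form of Theorem \ref{integer}.

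For $j\ge0$ and $|\omega|=1$, let $\Pi_{j,\omega}$ be the orthogonal projection onto the functions of the form
$$
\omega^{x_j+bx_{j-1}+\cdots+b^jx_0}\,f(\sigma^{j+1}x),\qquad f\in H.
$$
Put $E_{j+1}=\Pi_{j,1}$, and $E_j=I$ for $j\le0$. So $E_j$ projects onto the functions which do not depend on $x|j$, and $E_j$ decreases to $P_0$. Define
$$
M_j=\sum_{\omega\in W}\Pi_{j,\omega},\qquad R_g=\sum_{j\ge g}M_j .
$$
Fix $h\ge1$ such that $\omega^{b^h}=1$ for all $\omega\in W$. The range of $M_j$ lies in that of the projection $L_j=E_{j-h+1}-E_{j+1}$, and $\sum_jL_j\le hI$. Hence $\|R_g\|\le h\,\sharp W$, and $R_g\to0$ strongly.

\begin{theorem}\label{detailed}
The following are equivalent.
\begin{itemize}
\item[(1)] $\mu$ admits a Fourier frame.
\item[(2)] $\sup_n\kappa(D_n)<\infty$.
\item[(3)] $R_0\ge c(I-P_0)$ for some $c>0$.
\end{itemize}
\end{theorem}

Theorem \ref{integer} follows from it. Indeed, for $f\in V_1$ we have $\langle R_0f,f\rangle=\sum_{\omega\in W}|\widehat f(\omega)|^2$, so (3) implies that $D$ is determined by $W$. If $D$ is determined by the elements of $W$ with $\omega^b=1$, then $M_j\ge c(E_j-E_{j+1})$ with $c>0$ independent of $j$, and (3) follows by summation.

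The implication (1)$\Rightarrow$(2) is Proposition \ref{necessary}. We prove the other two.

\subsection{Reduction to roots of unity}\label{reduction}

We prove (2)$\Rightarrow$(3). The argument takes place on $\Sigma$ and does not use the separation condition.

Let $B>\sup_n\kappa(D_n)$, and let $f\in V_n$ have mean zero. For $l\ge1$, take a measure $\tau$ on $Z(D_{l+n})$ satisfying (\ref{kappa}) with bounds $1$ and $B$. For each $\chi\in Z(D_{l+n})$ there is $j<l+n$ such that $\omega=\chi(b^{-j})$ is a root of $m$. As an element of $V_{l+n}$, the character $\chi$ then lies in the range of $\Pi_{j,\omega}$. So the characters attached to a given pair $(j,\omega)$ contribute at most $B\|\Pi_{j,\omega}F\|^2$ to $\int|\widehat F|^2d\tau$, for every $F\in V_{l+n}$.

Take $F=f\circ\sigma^l$. For a root $\omega$ of $m$, we have $\Pi_{j,\omega}F=0$ if $j<l$. Writing the other indices as $j=l+i$, we obtain
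$$
\|f\|^2\le B\sum_{i<n}\ \sum_{|\omega|=1,\ m(\omega)=0}\|\Pi_{i,\omega}f\|^2\prod_{s=i+1}^{i+l}|m(\omega^{b^s})|^2 .
$$
Each product is at most $1$. If it does not tend to $0$ as $l\to\infty$, then $|m(\omega^{b^s})|\to1$. Since $0\in D$ and $\gcd D=1$, this gives $\omega^{b^s}\to1$. The fixed point $1$ of $z\mapsto z^b$ is repelling, so $\omega^{b^s}=1$ for large $s$, that is, $\omega\in W$. Letting $l\to\infty$, we get $\|f\|^2\le B\langle R_0f,f\rangle$. This proves (3).

\subsection{Construction of the frame}

We prove (3)$\Rightarrow$(1). The operator $R_g$ only detects functions which are independent of the first digits, so it does not satisfy the hypothesis of Proposition \ref{criterion}. We shall place copies of it at many depths, and add one more operator for what all these copies miss.

\begin{lemma}\label{cutoff}
Assume {\rm (3)}. For all $g\ge0$ and $\delta>0$, there is $g'>g$ such that
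$$
R_g\ge\frac c2(E_{g'}-P_0)-\delta I .
$$
\end{lemma}

\begin{proof}
For $l\ge1$, put $\theta_i=\min\{1,\max(i-g,0)/l\}$ and $F=\sum_{i\ge0}\theta_i(E_i-E_{i+1})$. The operator $F$ commutes with $L_j$, and $\|(F-\theta_j)L_jf\|\le(h/l)\|L_jf\|$. Moreover
$$
M_j^{1/2}Ff=\theta_jM_j^{1/2}f+M_j^{1/2}(F-\theta_j)L_jf .
$$
Since $Ff$ has mean zero, (3) gives
\begin{align*}
c\|(E_{g+l}-P_0)f\|^2\le c\|Ff\|^2&\le\sum_j\|M_j^{1/2}Ff\|^2\\
&\le2\langle R_gf,f\rangle+2h^3l^{-2}\,\sharp W\,\|f\|^2 .
\end{align*}
Take $g'=g+l$ with $l$ large.
\end{proof}

{\em Step I: localization.}
If $x\sim y$ and $\pi x-\pi y\in b^{-j}\Z$, then $x_i=y_i$ for all $i>j$, because the digits are distinct modulo $b$. Hence $\Pi_{j,\omega}=S_\varphi$ for the admissible function
$$
\varphi(nb^{-j})=N^{-j-1}\omega^n\quad(n\in\Z),\qquad\varphi=0\ \text{ outside }b^{-j}\Z .
$$
Write $\eta=\int e_\xi\,d\nu_0(\xi)$, where $\nu_0$ is a probability measure. Regarding $e_\xi$ as a multiplication operator, define
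$$
\Phi(S)=\int e_\xi\,S\,e_{-\xi}\,d\nu_0(\xi).
$$
The map $\Phi$ preserves order, fixes $I$, and is continuous for the weak convergence of sequences. The operator $\Phi(P_0)=X_{\nu_0}$ is compact, and $\langle\Phi(P_0)1,1\rangle=c_0$.

We have $\Phi(T_t)=\eta(t)T_t$. By (\ref{sep}), $T_t^{(n)}=T_{b^{-n}t}$ for $t\in U$. So $\Phi(S_\varphi)^{(n)}$ is the operator attached to the admissible function $t\mapsto(\eta\varphi)(b^nt)$. By Proposition \ref{realize} and Lemma \ref{mazur},
\begin{equation}\label{copies}
\Phi(R_g)^{(n)}\in\oC\qquad(g,n\ge0).
\end{equation}

Put $C=2/(cc_0)$, and let $k$ and $\varepsilon$ be given. Choose $g$ with $C\langle\Phi(R_g)1,1\rangle\le\varepsilon$. Then choose $g'$ by Lemma \ref{cutoff}, with $\delta=1/(2C)$. We get
\begin{equation}\label{dominate}
C\,\Phi(R_g)\ge c_0^{-1}\Phi(E_{g'})-\tfrac12I-c_0^{-1}\Phi(P_0).
\end{equation}

{\em Step II: averaging over the depth.}
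Let $\Gamma=\Z[1/b]$, with the discrete topology. To a trigonometric polynomial $w(\chi)=\sum_t\varphi(t)\chi(t)$ on $\widehat\Gamma$ we attach the operator $\Theta(w)=\sum_t\varphi(t)T_t$. We have $\Theta(1)=I$, and $\Theta(w)\in\oC$ for $w\ge0$ by Proposition \ref{realize}. So $\Theta$ extends by continuity to a positive linear map on the continuous functions on $\widehat\Gamma$, and it sends non-negative functions into $\oC$.

By Step I, $\Phi(E_{g'})=S_\psi$ for a positive definite function $\psi$ with finite support in $\Gamma\cap U$. Put
$$
w_n(\chi)=\sum_s\psi(s)\chi(b^{-n}s),\qquad\beta=\langle S_\psi1,1\rangle\ge c_0 .
$$
The functions $w_n$ are non-negative and uniformly bounded, and $\Theta(w_n)=\Phi(E_{g'})^{(n)}$. Let $\tau$ be the finite positive measure on $\widehat\Gamma$ defined by $\int w\,d\tau=\operatorname{tr}(P_k\Theta(w)P_k)$.

We claim that $w_n\to\beta$ weakly in $L^2(\tau)$. Testing against the functions $\chi\mapsto\chi(t)$, we see that it is enough to prove
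\begin{equation}\label{mixing}
T_{t+b^{-n}s}\to\langle T_s1,1\rangle\,T_t\quad\text{weakly}\qquad(t\in\Gamma,\ s\in\Gamma\cap U).
\end{equation}
Take $r\ge1$ with $t\in b^{1-r}\Z$. Each set $\pi u+b^{-r}K$, $u\in D^r$, lies in its own cell of the grid $b^{1-r}\Z$, and the translation by $t$ permutes the cells. For almost every $x$, the point $\pi x$ is interior to its cell, and then so is $\pi x-b^{-n}s$ for large $n$. For such $x$ and $n$, the translation by $t$ acts only on $x|r$ and the translation by $b^{-n}s$ acts only on $\sigma^rx$. Thus $T_{t+b^{-n}s}f(x)=T_tT_s^{(n)}f(x)$. By dominated convergence, $T_{t+b^{-n}s}f-T_tT_s^{(n)}f\to0$ in $H$ for bounded $f$. Together with (\ref{shift}), this gives (\ref{mixing}).

By the claim and Mazur's theorem, there is a finite convex combination $\bar w=\sum_{n\ge k}\alpha_nw_n$ such that $\int|1-\bar w/\beta|\,d\tau\le\varepsilon$.

{\em Step III: conclusion.}
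Put $w=\max(1-\bar w/\beta,0)$ and
$$
S=\Theta(w)+C\sum_n\alpha_n\Phi(R_g)^{(n)} .
$$
By (\ref{copies}), $S\in\oC$. Since $0\le w\le1$, we have $\|S\|\le1+Ch\,\sharp W$, a bound independent of $k$ and $\varepsilon$. By (\ref{shift}),
$$
\|P_kSP_k\|\le\int w\,d\tau+C\langle\Phi(R_g)1,1\rangle\le2\varepsilon .
$$
Finally $w+\bar w/c_0\ge1$, so (\ref{dominate}) gives
$$
S+c_0^{-1}\sum_n\alpha_n\Phi(P_0)^{(n)}\ge\Theta(w+\bar w/c_0)-\tfrac12I\ge\tfrac12I .
$$
The operator added to $S$ is compact. Hence Proposition \ref{criterion} applies, and Theorem \ref{detailed} is proved.

\section{Sets determined by their zeros in $\mathbb{Z}/p^\gamma\mathbb{Z}$}

In $\Z/p^\gamma\Z$, spectrality, tiling and $p$-homogeneity are equivalent \cite{FFS}. We show that the apparently weaker property of being determined by the zeros already implies them.

\begin{lemma}\label{homogeneous}
Suppose that a finite set $D\subset\Z$ is determined by those roots of $m$ whose order is a power of $p$. Then $D$ is $p$-homogeneous.
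\end{lemma}

\begin{proof}
Let $\mathcal I$ be the set of $i\ge0$ such that $m$ vanishes at one, hence at every, root of unity of order $p^{i+1}$. For $i\in\mathcal I$, the polynomial $m$ is divisible by $\sum_{s<p}z^{sp^i}$. This means that each class of $D$ modulo $p^i$ is equally divided among its $p$ subclasses modulo $p^{i+1}$.

Suppose that, for some $i\notin\mathcal I$, a class modulo $p^i$ contains two non-empty classes $E$ and $E'$ modulo $p^{i+1}$. Consider the non-constant function
$$
f=\frac{1_E}{\sharp E}-\frac{1_{E'}}{\sharp E'} .
$$
Its Fourier transform vanishes at the roots of unity of order dividing $p^i$. For $j\in\mathcal I$ with $j>i$, both $E$ and $E'$ are unions of classes modulo $p^j$, so $\widehat f$ vanishes at the roots of order $p^{j+1}$. This contradicts the hypothesis. So no class splits at a level outside $\mathcal I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primepower}]
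The equivalence (c)$\Leftrightarrow$(d) is proved in \cite[Section 4]{FFS}, where both are also shown to be equivalent to the spectrality of $D$ in $\Z/p^\gamma\Z$. The implication (c)$\Rightarrow$(b) is then given by \cite[Section 7]{FFS} for $\Qp$, and by \cite{LW} for $\R$. Clearly (b) implies (a).

Assume (a), and put $b=p^\gamma$. Dividing $D$ by $\gcd D$ changes neither the numbers $\kappa(D_n)$ nor the $p$-homogeneity. Likewise, the sets $D_n$ formed with the ratios $b$ and $1/b$ differ only by a dilation. So Proposition \ref{necessary} gives condition (2) of Theorem \ref{detailed} for $D/\gcd D$. By Section \ref{reduction}, condition (3) holds as well, and this set is determined by $W$. Lemma \ref{homogeneous} gives (c).
\end{proof}

\section{Examples}

{\em Example 1.} Let $D=\{0,1\}$ and let $b$ be odd. For $\rho=b^{\pm1}$, the set $D_2$ is a dilate of $\{0,1,b,b+1\}$. Every zero of $(1+z)(1+z^b)$ is a zero of $1+z^b$. So $D_2$ is not determined by its zeros, and there is no frame. In $\R$ this is the theorem of \cite{DLT}.

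In $\Qp$ with $p$ odd, it shows that the ratio $p$ gives no frame. By Theorem \ref{two}, the ratio $p/2$ does give one, although it has the same absolute value. The Fourier transform of the latter measure never vanishes, so no two characters are orthogonal for it.
\medskip

{\em Example 2.} The polynomial $1+z+z^3$ has no zero on the unit circle. So $D=\{0,1,3\}$ gives no frame for any ratio satisfying the separation condition. On the other hand, $D=\{0,1,\dots,N-1\}$ is determined by the non-trivial $N$-th roots of unity. It gives a frame for every transcendental ratio satisfying the separation condition, in $\R$ and in $\Qp$.
\medskip

{\em Example 3 (proof of Theorem \ref{thirty}).} Let $b=30$ and $D=\{0,1,7,13,19,20\}$. The separation condition holds because $\rho K\subset[0,20/29]$. Let $\zeta$ be a primitive $30$-th root of unity. The numbers $\zeta^{a+5}$, $a\in D$, are the four primitive fifth roots of unity and the two primitive sixth roots of unity. Their sum is $-1+1=0$.

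Suppose that $f$ has rational values and $\sum f(a)\zeta^{a+5}=0$. The fifth and sixth cyclotomic fields intersect in $\Q$, so both partial sums are rational. Hence $f$ is constant on each of the two groups of digits, and the two constants are equal. The space of functions whose Fourier transforms vanish at all primitive $30$-th roots of unity is defined over $\Q$. So it consists of the constants, and Theorem \ref{integer} gives a Fourier frame.

Next we find $W$. We have
\begin{align*}
6m(z)={}&(z^8+z^7-z^5-z^4-z^3+z+1)\\
&\times(z^4+1)(z^8+z^5-z^4+z^3+1).
\end{align*}
The first two factors are the cyclotomic polynomials of orders $30$ and $8$. The third equals $z^4(y^4-4y^2+y+1)$ with $y=z+z^{-1}$, and this quartic is irreducible over $\Q$. If the third factor vanished at a root of unity, it would therefore be a cyclotomic polynomial of degree $8$, that is, of order $15$, $16$, $20$, $24$ or $30$. It is none of these. So $W$ consists of the roots of unity of orders $30$ and $8$.

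Suppose that there is a tight frame. Apply Proposition \ref{necessary} to functions of the last digit $x_{n-1}$, and normalize the bounds to $1$. A character $\chi$ of $\langle D_n\rangle$ is given by $\omega=\chi(b^{1-n})$, and it has $\tau$-mass at most $1$. So every $f$ on $D$ with mean zero satisfies
$$
\|f\|^2=\sum_{|\omega|=1,\ m(\omega)=0}c_\omega|\widehat f(\omega)|^2,\qquad 0\le c_\omega\le\prod_{s=1}^{n-1}|m(\omega^{b^s})|^2 ,
$$
with weights $c_\omega$ independent of $f$. Let $n\to\infty$ along a subsequence. As in Section \ref{reduction}, only the weights on $W$ survive, and we obtain
$$
1+\sum_{\omega\in W}c_\omega\omega^t=\begin{cases}6&\text{if }t=0,\\0&\text{if }t\in(D-D)\setminus\{0\}.\end{cases}
$$
Let $\alpha$ and $\alpha'$ be the total weights of the roots of orders $30$ and $8$. The equation for $t=0$ gives $\alpha+\alpha'=5$. The differences $6$, $12$ and $18$ belong to $D-D$. Adding the real parts of the equations for $t=6$ and $t=18$, we get $2-\alpha/2=0$. Subtracting those for $t=12$ and $t=18$, we get $\alpha'=0$. These three relations are incompatible, so no tight frame exists. \qed

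\end{document}
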